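# Nonpartitionable spheres, Garsia's conjecture, and the Stanley depth of ideals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct nonpartitionable simplicial spheres and balls in every dimension at least three. The method is a weighted form of tile counting. It also disproves Garsia's conjecture on Cohen–Macaulay posets and Stanley's depth conjecture for monomial ideals, and shows that depth can exceed Stanley depth by an amount linear in the number of variables.

## 1. Introduction

An *interval* of a simplicial complex Δ is a set [R,F] = {σ : R ⊆ σ ⊆ F} with R ⊆ F ∈ Δ. It is a *tile* if F is a facet. A pure complex is *partitionable* if its set of faces, including ∅, is a disjoint union of tiles.

### Previous results

Shellable complexes are partitionable, and so are convexly realizable balls [S2, §III.2]. Stanley conjectured that every Cohen–Macaulay complex is partitionable. Garsia [G, Remark 5.2] conjectured this for order complexes of Cohen–Macaulay posets.

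Duval, Goeckner, Klivans and Martin [DGKM] disproved Stanley's conjecture, and Juhnke-Kubitzke and Venturello [JV] found a balanced counterexample. These examples are not manifolds, and they leave Garsia's conjecture open. Whether every simplicial ball is partitionable is Question 4.1 of [DGKM]. Even the case of Gorenstein* complexes, which include all spheres, is recorded as open in the 2026 paper [CGS]. The first constructible sphere failing the stronger property of shellability was found only recently, by Benedetti and Menara [BM].

Let S be a polynomial ring over a field. Stanley [S1] also conjectured that sdepth M ≥ depth M for multigraded S-modules M. The example of [DGKM] has sdepth S/I = depth S/I − 1. To my knowledge no larger gap was known, and the case of monomial ideals M = I remained open. Katthän's Betti poset conjecture [K] would imply both sdepth S/I ≥ depth S/I − 1 and sdepth I ≥ depth I.

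### New results

**Theorem A.** For every d ≥ 3 there are nonpartitionable simplicial d-spheres and d-balls. They can be chosen constructible, or alternatively flag. Every closed 3-manifold has a nonpartitionable flag triangulation.

The bound on d is sharp, since discs and 2-spheres are shellable.

**Theorem B.** There is a poset with 338 elements, Cohen–Macaulay over every field, whose order complex is not partitionable.

**Theorem C.** Over every field there is a squarefree monomial ideal I in 286 variables with

sdepth I ≤ 283,  depth I ≥ 284,  sdepth S/I ≥ 283.

So Stanley's conjecture fails for ideals. The inequality sdepth I ≥ sdepth S/I + 1, asked about by Rauf [R], fails too.

**Theorem D.** There is c > 0 such that, for infinitely many n, there are squarefree monomial ideals I and I′ in n variables with

depth I − sdepth I ≥ cn  and  depth S/I′ − sdepth S/I′ ≥ cn.

Moreover, I′ is generated by quadrics and S/I′ is Gorenstein.

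In particular, Katthän's conjecture is false.

### Method

Welschinger [W] treats partitions as unordered tilings. He counts faces tile by tile, with exceptional tiles as an error term, and combines this count with the Dehn–Sommerville relations. We also count tile by tile, letting the weight vary from face to face.

A *weight* is a function w: Δ → ℝ, extended additively to sets of faces. Call w a *certificate* if it is nonnegative on every tile and w(Δ) < 0. A complex with a certificate is not partitionable. The idea of letting many copies of a small complex compete for a few shared faces comes from [DGKM].

## 2. Spheres and balls

Write **1**(P) for the indicator of a statement P. Let M be a triangulated closed 3-manifold. For a nonempty face σ and a set of faces A, put

$$u_\sigma(A)=\mathbf 1(\sigma\in A)+\sum_{\tau\in A,\ \tau\supseteq\sigma}(-1)^{|\tau|}.$$

This is additive in A. The next lemma is a face-by-face analogue of the palindromic property in [W].

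**Lemma 1.** We have u_σ(M) = 2, and for every tile

$$u_\sigma([R,F])=\mathbf 1(R\subseteq\sigma\subseteq F)+\mathbf 1(F\setminus R\subseteq\sigma\subseteq F).$$

*Proof.* The link of σ is a sphere of dimension 3 − |σ|. By its Euler characteristic, the alternating sum for A = M equals 1.

For a tile, both sides vanish unless σ ⊆ F. In that case the alternating sum runs over [R∪σ, F]. It equals 1 if R∪σ = F, and 0 otherwise. ∎

### 2.1 A ball with nine vertices

Let G be generated by the 17 tetrahedra in the table. Their order is a shelling. Each tetrahedron after the first is glued along one or two boundary triangles of the preceding ball, namely its triangles that do not contain the minimal new face.

| Tetrahedron | Minimal new face | Edge made interior | Triangles in ∂G |
|---|---|---|---|
| 1579 | ∅ | | |
| 1457 | 4 | | 457 |
| 1479 | 49 | 17 | 479 |
| 1589 | 8 | | 189 |
| 5789 | 78 | 59 | 789 |
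| 2578 | 2 | | |
| 1258 | 12 | 58 | 128 |
| 1245 | 24 | 15 | |
| 1249 | 29 | 14 | 129 |
| 2678 | 6 | | 678 |
| 2567 | 56 | 27 | 567 |
| 2456 | 46 | 25 | 456 |
| 2469 | 69 | 24 | |
| 2368 | 3 | | 238 |
| 2369 | 39 | 26 | 239 |
| 3469 | 34 | 69 | 349 |
| 3468 | 48 | 36 | 348, 468 |

Thus G is a shellable 3-ball with 11 interior edges, and 13 of its tetrahedra have a boundary triangle. The cycle 1, 2, …, 9, 1 splits ∂G into two discs:

- D, with triangles 128, 189, 238, 348, 456, 468, 678;
- D′, with triangles 129, 239, 349, 457, 479, 567, 789.

**Lemma 2.** Suppose a partitionable closed 3-manifold M contains m copies of G, no two sharing a tetrahedron, which use n vertices in total. Then m ≤ 2n.

*Proof.* Fix a partition and a copy of G. Suppose that all its tiles [R,F] with F ∈ G have |R| = 2.

Let u be the sum of u_e over the interior edges e of G, so that u(M) = 22. Every tetrahedron of M containing such an edge lies in G. Hence only the tiles with F ∈ G contribute to u(M).

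Each of them contributes the number of interior edges among the two opposite edges R and F∖R. Every triangle of F contains one of these two edges. So a tetrahedron with a boundary triangle contributes at most 1. This gives 22 ≤ 13 + 2·4 = 21, a contradiction.

Every copy therefore has a tile with |R| ≤ 1 or |F∖R| ≤ 1. On that tile, u_x ≥ 1 for some vertex x ∈ F. Summing u_x over the n vertices and over all tiles gives m ≤ 2n. ∎

The pairs of opposite edges behave like the angles π in Lackenby's taut triangulations [L].

### 2.2 A constructible sphere

Let U = {1,…,9} × ℤ/19. Enumerate as A₁,…,A_m the m = 361 sets

{(i, a+bi) : 1 ≤ i ≤ 9},  a, b ∈ ℤ/19.

Any two share at most one point. Form a cycle C by listing the nine blocks {i} × ℤ/19 in order, with one extra vertex after each block. The points of A_t occur on C in the order of their first coordinates, and no two are adjacent.

Let G_t, D_t, D′_t be the copies of G, D, D′ on A_t, where vertex i is the point with first coordinate i. The set A_t cuts C into nine arcs. Close each arc by the edge joining its ends, and cone off the resulting cycle with a new vertex. Let N_t be the union of these nine discs. Then

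E_t = N_t ∪ D_t and E′_t = N_t ∪ D′_t

are discs with boundary C. Take new vertices z₀,…,z_m and put

$$L_t=(z_{t-1}*E_t)\ \cup\ G_t\ \cup\ (z_t*E'_t).$$

(Discs with a common boundary cycle are also used in [BM].)

We use one fact repeatedly: if two constructible 3-balls intersect exactly in a disc lying in both boundaries, their union is a constructible 3-ball.

The three pieces of L_t are shellable balls. The first two meet in D_t, and their union meets the third in E′_t. So L_t is a constructible ball with boundary (z_{t−1} ∗ C) ∪ (z_t ∗ C).

Let t ≥ 2. A face of L_t outside z_{t−1} ∗ C contains z_t, or a cone vertex of N_t, or two points of A_t. No face of an earlier L_s does. So L_t meets L₁ ∪ … ∪ L_{t−1} exactly in the disc z_{t−1} ∗ C. By induction, L₁ ∪ … ∪ L_m is a constructible ball with boundary (z₀ ∗ C) ∪ (z_m ∗ C).

Remove one edge e from C to get a path C′. Attach the shellable ball z₀ ∗ z_m ∗ C′ along the disc (z₀ ∗ C′) ∪ (z_m ∗ C′). The result is a constructible ball B whose boundary is that of the tetrahedron F = {z₀, z_m} ∪ e. Hence Σ = B ∪ {F} is a constructible 3-sphere.

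Since 361 > 2|U| = 342, Lemma 2 shows that **Σ is not partitionable**. Neither is B, because adding [F,F] to a partition of B would partition Σ.

### 2.3 Flag triangulations

We use two tools from PL topology.

1. If a finite complex K embeds piecewise linearly in a PL manifold, then some triangulation of that manifold contains K as a subcomplex [AP, Theorem 2].

2. For a subcomplex K ⊆ M, stellarly subdivide all faces outside K in order of decreasing dimension. Each face of the result consists of a face σ ∈ K and the barycentres of a chain of faces outside K containing σ. Hence K becomes an induced subcomplex, and the result is flag if K is flag.

Let L be the complex formed by the 32 triangles of the snub cube. It is flag and has 24 vertices. Each vertex lies on exactly one omitted square, so its link in L is a path.

Let H be a finite 24-regular graph of girth at least 7 [ES], with n vertices. For each vertex x, place a copy L_x of L on its set of neighbours N(x). Put

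$$K=\bigcup_x x*L_x.$$

By the girth condition, two vertices of N(x) are not adjacent in H and lie together in no cone other than x ∗ L_x. In particular K has 32n tetrahedra.

*The complex K is flag.* The vertices of a clique have pairwise distance at most 2 in H. The ball of radius 2 about one of them is a tree, and it contains all paths of length at most 2 between its vertices. So the clique lies in {x} ∪ N(x) for some x. It is then a clique, and hence a face, of x ∗ L_x.

*Every closed 3-manifold has a triangulation containing K.* Give the manifold its PL structure. By (1), it has a triangulation containing H. We add the cones one at a time.

Suppose K′, the union of H and some of the cones, is a subcomplex of a triangulation M. By (2) we may assume it is induced. Let x ∗ L_x be a cone not yet added. Let Z be the 2-sphere lk_M(x), and let Λ = lk_{K′}(x). Since K′ is induced, K′ ∩ (x ∗ Z) = x ∗ Λ.

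The complex Λ is a disjoint union of pieces Λ_a, for a ∈ N(x). If the cone at a has not been added, Λ_a is the point a. Otherwise Λ_a = a ∗ lk_{L_a}(x), a disc with a on its boundary.

View L_x on the surface of the snub cube. For each a of the second kind, draw a small disc in the square at a, meeting L_x only in a. Take these discs pairwise disjoint. In a 2-sphere, a disjoint family of points and PL discs, each disc with a marked boundary point, is determined up to PL homeomorphism by its labelling. So there is a PL homeomorphism from the snub cube surface to Z taking each a to a and each small disc onto Λ_a.

This embeds L_x in Z so that it meets Λ exactly in N(x). Coning embeds x ∗ L_x so that it meets K′ exactly in the edges from x to N(x), with their endpoints. That is also the abstract intersection of the two complexes. Hence K′ ∪ (x ∗ L_x) is PL embedded, and (1) completes the induction.

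Applying (2) once more gives a flag triangulation M containing K.

**Lemma 3.** This triangulation M has a certificate.

*Proof.* Put

$$w(A)=\sum_{e\in E(H)}u_e(A)-\#\{\text{tetrahedra of }K\text{ in }A\}.$$

Then w(M) = 2·12n − 32n < 0. By Lemma 1, a tile [R,F] with F ∉ K has nonnegative weight.

Now let F = {x,a,b,c} be a tetrahedron of x ∗ L_x. One of R and F∖R contains x. If that set has at most two elements, it lies in one of the edges xa, xb, xc of H. Otherwise the other set has at most one element, and it lies in one of these edges. In both cases Lemma 1 gives w([R,F]) ≥ 0. ∎

*Proof of Theorem A.* Lemma 3 covers closed 3-manifolds, including S³.

Delete a vertex v from the flag sphere M to get a flag ball. The faces of M containing v are partitioned into tiles by a shelling of lk(v). So a partition of the ball would extend to M, and none exists.

Section 2.2 gives the constructible examples in dimension three. Cones and suspensions preserve constructibility and flagness. A partition of a complex induces one of the link of any vertex v, with tiles [R∖v, F∖v] for F ∋ v. So iterated cones of our balls and iterated suspensions of our spheres are not partitionable. ∎

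## 3. A nonpartitionable Cohen–Macaulay poset

Let i, j, k range over {1,…,q}. The poset P has the following elements.

| Rank | Elements |
|---|---|
| 1 | o, a_i, α_{ik} |
| 2 | p_i, b_{ik}, e_{ijk}, s_{ijk} |
| 3 | r_j, c_{jk}, f_{ijk}, t_{ijk} |
| 4 | ω, d_j, δ_{jk} |

For every triple (i,j,k), impose the following cover relations, written without indices.

- Ranks 1 and 2: p > o, a;  b > a, α;  e > o, α;  s > a.
- Ranks 2 and 3: p < r, t;  b < c, f, t;  e < c, t;  s < r, c, f.
- Ranks 3 and 4: r < ω, d;  c < d, δ;  f < ω, δ;  t < d.

The poset is graded and has 4q³ + 4q² + 4q + 2 elements. It is self-dual, by exchanging i with j and

o↔ω, a↔d, α↔δ, p↔r, b↔c, e↔f, s↔t.

**Lemma 4.** P is Cohen–Macaulay over every field.

*Proof.* Adjoin a minimum and a maximum to P. Links in the order complex of P are joins of open intervals of this bounded poset. By Reisner's criterion, it suffices to show that the one-dimensional open intervals are connected and those of higher dimension are contractible. We check this up to duality.

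*Below an element of rank 3.*

- Below t_{ijk} is the hexagon o–p–a–b–α–e–o.
- Below f_{ijk} is the path s–a–b–α.
- Below c_{jk} is the union over i of the paths o–e–α–b–a–s. This is a tree.
- Below r_j is the union over i, k of the paths o–p–a–s. This is a tree.

*Between comparable elements of ranks 1 and 4.*

- (o, ω) is the complete bipartite graph on the p_i and the r_j.
- (o, d_j) is the union over i, k of the paths r_j–p–t–e–c.
- (o, δ_{jk}) is the union over i of the edges c_{jk}–e.
- (a_i, d_j) is the union over k of the hexagons p_i–t–b–c–s–r_j–p_i.
- (a_i, δ_{jk}) is the cycle b–c–s–f–b.
- (α_{ik}, δ_{jk}) is the path e–c–b–f.

All these graphs are connected.

*Higher dimensions.* Let Q be either the set of elements below an element of rank 4, or the set of all elements of rank at most 3. Its elements r, c, f are apexes of cones over trees. Deleting them preserves the homotopy type.

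Below δ_{jk}, what remains is the tree below c_{jk}. In the other cases, e_{ijk} is present exactly when t_{ijk} is. The hexagonal disc with apex t_{ijk} then collapses through its free arc o–e_{ijk}–α_{ik}. After these collapses we are left with the tree formed by all paths o–p_i–a_i–b_{ik}–α_{ik}, with some leaves s_{ijk} attached. So Q is contractible.

Finally, P is obtained from its contractible part of rank at most 3 by coning off contractible subcomplexes. Hence P is contractible. ∎

*Proof of Theorem B.* For each triple (i,j,k), consider

- the three facets ascd, abcd, abtd;
- the four triangles scd, acd, abd, abt;
- the three edges c_{jk}d_j, a_i d_j, a_i b_{ik}.

The four triangles lie in no other facets. Indeed, s covers only a, the element t is covered only by d, and

(a_i, c_{jk}) = {s_{ijk}, b_{ik}},  (b_{ik}, d_j) = {c_{jk}, t_{ijk}}.

Each listed facet contains exactly two listed triangles, and these intersect in a listed edge.

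Over all triples there are 3q³ such facets, 4q³ such triangles and only 3q² such edges. Give the facets and edges weight 1, the triangles weight −1, and all other faces weight 0.

A tile containing a listed triangle contains a listed facet. A tile containing two also contains their intersection. So every tile has nonnegative weight. The total weight is 3q² − q³, which is negative for q = 4. In that case |P| = 338. ∎

## 4. Stanley's conjecture for ideals

Let Γ be a complex on an n-element set V. Let I(Γ) be the ideal generated by the monomials ∏_{v∉σ} x_v for σ ∈ Γ.

For a family A of subsets of V, let ν(A) be the least r such that A is a disjoint union of intervals [R,F] with |R| ≤ r. We use two standard results.

- For squarefree I, the Stanley depth of I is the largest s such that the supports of the squarefree monomials in I can be partitioned into intervals whose tops have size at least s. The same holds for S/I, using the squarefree monomials outside I [HVZ]. Taking complements gives

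$$\operatorname{sdepth} I(\Gamma)=n-\nu(\Gamma),\qquad \operatorname{sdepth} S/I(\Gamma)=n-\nu(2^V\setminus\Gamma).$$

- Call Γ *r-Leray* if all its induced subcomplexes have zero reduced homology in degrees at least r. By Hochster's formula and Alexander duality [MS, Chapter 5], this implies pd I(Γ) ≤ r. Hence depth I(Γ) ≥ n − r.

### The complex

Let X′ be generated by the two simplices 12346 and 13456. Remove the intervals [124, 12346] and [356, 13456]. The remaining complex X has facets

1236, 2346, 1346, 1345, 1456.

Up to relabelling, X is the ball in [DGKM, Remark 3.6].

For i, j, k ∈ {1,…,q}, take copies of X and X′ on the vertices

1_{jk}, 2_k, 3_k, 4_i, 5_i, 6_{ij}.

Let Γ and Γ′ be the respective unions of these q³ copies. They have n = 2q² + 4q vertices. The *type* of a face is obtained by erasing its indices.

**Lemma 5.** If q ≥ 11, then ν(Γ) ≥ 3.

*Proof.* Call a face *marked* if its type is one of

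135, 134, 346, 246, 1236, 1456.

Each marked face determines (i,j,k), so there are 6q³ of them. A facet contains at most two marked faces. If it contains two, they intersect in an edge of type 13, 34 or 46.

Define w to be −1 on marked faces, 2 on edges of these three types, 1 on all other edges, and 0 elsewhere.

Consider an interval [R,F] of Γ with |R| ≤ 2. If it contains a marked face, it contains an edge. If it contains two, it contains an edge of weight 2. So its weight is nonnegative.

The numbers of edges are:

- q³ of each type 14, 15, 16, 26, 36;
- q² of each type 12, 13, 24, 34, 35, 46, 56;
- q of each type 23, 45.

Therefore w(Γ) = −q³ + 10q² + 2q, which is negative for q ≥ 11. So such intervals cannot partition Γ. ∎

**Lemma 6.** Γ is 2-Leray, and ν(2^V∖Γ) ≤ 3.

*Proof.* Call a full simplex, including {∅}, *r-good* for every r ≥ 0. For r ≥ 1, also call Δ r-good if it has a vertex v whose link is (r−1)-good and whose deletion is r-good.

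An r-good complex is r-Leray, by induction and the Mayer–Vietoris sequence. Its nonfaces, in any ground set, satisfy ν ≤ r + 1. For a simplex, group the nonfaces by their first element outside the simplex. In the inductive step, the nonfaces avoiding v are those of the deletion. The others are obtained by adding v to the nonfaces of the link.

We show that Γ′ is 2-good by deleting its vertices by type, in the order 1, 6, 2, 5, 3, 4. We must check that each link is 1-good at the moment of deletion.

- The link of 1_{jk} has facets 2_k3_k4_i6_{ij} and 3_k4_i5_i6_{ij}, with i varying. Delete from it the vertices of types 5, 6, 4 in turn. Each has a simplex as its link, and an edge remains.
- The link of 6_{ij} then has facets 2_k3_k4_i and 3_k4_i5_i, with k varying. Delete types 2 and 3 in the same way.
- All later links are trees, sets of points, or {∅}. These are 1-good.

So Γ′ is 2-Leray and ν(2^V∖Γ′) ≤ 3.

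A triangle of type 124 or 356 determines (i,j,k) and lies in a unique facet of Γ′. Hence Γ′∖Γ is a disjoint union of intervals whose bottoms are these triangles. This gives ν(2^V∖Γ) ≤ 3.

In an induced subcomplex, adding one of these intervals either does nothing, attaches a single 2-cell, or reverses a collapse. Each of these operations is injective on homology in degrees at least 2. Since Γ′ is 2-Leray, so is Γ. ∎

Taking q = 11 gives n = 286 and proves Theorem C. ∎

## 5. Unbounded gaps

Katthän [K] suggested amplifying a gap by tensor products, and noted the obstacle that Stanley depth is only superadditive. Weights overcome this obstacle.

The face poset of the N-fold join Δ^{∗N} is the product Δ^N. Its intervals are products J₁ × … × J_N of intervals of Δ. Below, |J| is the number of faces in J.

**Lemma 7.** Let w be a weight with w(Δ) < 0, let κ > 0, and let g be an integer-valued function on intervals. Suppose that

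w(J) ≥ −κ g(J) |J|

for every interval J of Δ. Then there is ε > 0 such that, for every N, every interval partition of Δ^{∗N} has a member with g(J₁) + … + g(J_N) ≥ εN.

*Proof.* Choose η > 0 so that μ = 1 − ηw is positive on every face. Put λ = 1 + ηκ and ρ = μ(Δ)/|Δ|. Both exceed 1. Bernoulli's inequality holds for all integer exponents, so

$$\mu(J)\le\bigl(1+\eta\kappa\,g(J)\bigr)|J|\le\lambda^{g(J)}|J|.$$

Let h be the largest value of g(J₁) + … + g(J_N) in a given partition. Summing over its members gives

$$\rho^N|\Delta|^N=\sum\prod_{\ell}\mu(J_\ell)\le\lambda^h\sum\prod_\ell|J_\ell|=\lambda^h|\Delta|^N.$$

So ε = log ρ / log λ works. ∎

*Proof of Theorem D.*

*Quotients.* Let M be the flag 3-sphere of §2.3, with its certificate w. Put g([R,F]) = 4 − |F| and κ = max |w|. The hypothesis of Lemma 7 holds: g = 0 on tiles, and g ≥ 1 on all other intervals.

Let I′ be the Stanley–Reisner ideal of M^{∗N}. By Lemma 7 and [HVZ],

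sdepth S/I′ ≤ (4 − ε)N.

The complex M^{∗N} is a flag sphere of dimension 4N − 1. So I′ is generated by quadrics, and S/I′ is Gorenstein of depth 4N.

*Ideals.* Take Γ from §4 with q = 28. Modify the weight of Lemma 5 by giving each vertex weight 8 and the empty face weight 32. The total weight is now

−q³ + 26q² + 34q + 32 = −584.

Put g([R,F]) = |R| − 2 and κ = 1. The hypothesis of Lemma 7 holds for each interval J = [R,F]:

- If |R| = 0, then w(J) ≥ 32 ≥ 2|J|.
- If |R| = 1, then w(J) ≥ 8 ≥ |J|.
- If |R| = 2, then w(J) ≥ 0.
- If |R| ≥ 3, then J contains at most one marked face, so w(J) ≥ −1.

Hence ν(Γ^{∗N}) ≥ (2 + ε′)N for some ε′ > 0 independent of N.

The ideal I = I(Γ^{∗N}) is the tensor product over the field of N copies of I(Γ) in disjoint variables. So pd I ≤ 2N by Lemma 6, and depth I − sdepth I ≥ ε′N.

In both families the number of variables is a fixed multiple of N. Taking n divisible by both multipliers completes the proof. ∎

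## 6. What is not settled

These examples do not decide partitionability for two-dimensional Cohen–Macaulay complexes, or for barycentric subdivisions of Cohen–Macaulay simplicial complexes. They also do not decide Herzog's weaker conjecture sdepth I ≥ sdepth S/I [H].
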